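# The Prime Spectrum of Quantum Matrices and its Poisson Counterpart

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study the prime ideals of the algebra $\mathcal O_q(M_{m,n})$ of quantum matrices, where $q\in\mathbb C^\times$ is not a root of unity. We construct one linear bijection $\mathcal O(M_{m,n})\to\mathcal O_q(M_{m,n})$ that carries the Poisson prime ideals onto the prime ideals. From this we deduce Goodearl's conjecture for quantum matrices of every size: the prime spectrum is homeomorphic to the Poisson prime spectrum, and the primitive spectrum to the space of symplectic leaves. The proof also covers all quantum Schubert cell algebras of type $A$, and $U_q^+(\mathfrak g)$ for every simple Lie algebra $\mathfrak g$. Finally, we describe all inclusions between prime ideals of these algebras, confirming for them a conjecture of Brown and Goodearl.

## 1. Introduction

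Let $q\in\mathbb C^\times$ be a number that is not a root of unity. In [HL], T. Hodges and T. Levasseur began the comparison of the primitive ideals of a quantized coordinate ring with the symplectic leaves of its semiclassical limit. For quantum matrices, both sides are well understood as sets. K. Goodearl and E. Letzter [GL1] divided the prime spectrum into finitely many strata, each the spectrum of a Laurent polynomial ring. G. Cauchon [Ca] indexed the strata by diagrams, and they were matched with torus orbits of leaves in [BGY, Y1, GLL].

These results do not say which primes of one stratum contain a given prime of another, so they do not determine the Zariski topology. Goodearl [Go2] conjectured that the prime spectrum of a generic quantized coordinate ring is homeomorphic to the Poisson prime spectrum of its semiclassical limit, with primitive ideals corresponding to Poisson primitive ideals. The published cases include quantum affine spaces [GL2], quantum $SL_2$ and $GL_2$ [Go2], and quantum $SL_3$ [Fr]. K. Brown and Goodearl [BG2] conjectured a formula for the way the strata are glued, and checked it in small cases, among them $2\times2$ matrices. To our knowledge, both conjectures have remained open for quantum matrices of general size.

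In this paper we prove both for all $m$ and $n$. Our argument resembles in outline the one by which O. Giselsson [Gi] classified the irreducible $*$-representations of the quantum matrix ball. He realizes the matrix algebra inside the quantum group $SU_q(2n)$, where a representation is labelled by a permutation and a point of a torus. He records it as a grid in which each box either survives or is collapsed. He then determines which torus parameters the matrix algebra can see.

These three steps have analogues for prime ideals. In the first step, we use a realization of matrix entries as ratios of minors of quantum $SL_{m+n}$, as in [DP, Y1]. The larger algebra supplies the dual canonical basis. The grid then shows that all the visible torus parameters come from extremal minors, and multiplication by these permutes the basis independently of $q$. As a result, each prime ideal is the *same subspace* for all $q$, including the Poisson case $q=1$.

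The comparison of ideals through a linear bijection of bases was used for quantum affine spaces in [GL2]. The multiplicative property of extremal minors is known, see [Ki, KKOP], and the box-by-box reduction goes back to [GL1, Ca]. What is new is the combination of these tools on all strata at once.

The paper is arranged as follows. Section 2 introduces the algebras and their bases. Section 3 recalls the strata and attaches a diagram to each of them. The main results are stated in Section 4 and proved in Section 5. Section 6 treats the conjecture of Brown and Goodearl, and then the remaining Schubert cells of finite type. For those we obtain the homeomorphism only modulo a finite group.

## 2. The algebras $\mathcal O_q(M_{m,n})$ and $R_q$

### 2.1. $\mathcal O_q(M_{m,n})$

This is the complex algebra with generators $x_{ij}$, $1\le i\le m$, $1\le j\le n$, and relations, for $i<k$ and $j<l$,
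$$x_{ij}x_{il}=qx_{il}x_{ij},\qquad x_{ij}x_{kj}=qx_{kj}x_{ij},\qquad x_{il}x_{kj}=x_{kj}x_{il},$$
$$x_{ij}x_{kl}-x_{kl}x_{ij}=(q-q^{-1})x_{il}x_{kj}.$$
Its semiclassical limit is the polynomial ring $\mathcal O(M_{m,n})$ with the bracket
$$\{x_{ij},x_{kl}\}=\big(\operatorname{sgn}(k-i)+\operatorname{sgn}(l-j)\big)x_{il}x_{kj}.$$

Throughout, $q$ is either $1$ or not a root of unity. **When $q=1$, the words ideal, prime, primitive and centre have their Poisson meaning**, and $\operatorname{Spec}$ and $\operatorname{Prim}$ are understood accordingly.

### 2.2. The quantum flag algebra

Let $\mathfrak g$ be a complex simple Lie algebra with Weyl group $W$, root lattice $Q$, weight lattice $X$ and dominant weights $X_+$. Short roots have squared length $2$. Let $U$ be the quantized enveloping algebra over $\mathbb Q(v)$, with
$$\Delta(E_i)=E_i\otimes1+K_i\otimes E_i,\qquad \Delta(F_i)=F_i\otimes K_i^{-1}+1\otimes F_i.$$
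For $\gamma\in Q$, the element $K_\gamma$ acts on vectors of weight $\eta$ by $v^{(\gamma,\eta)}$. Put $A=\mathbb Z[v,v^{-1}]$.

Let $B^\pm$ be the canonical basis of $U^\pm$, and $B(\lambda)$ that of the simple module $V(\lambda)$, $\lambda\in X_+$; see [Lu]. For $y\in W$, let $\xi_{y\lambda}$ be the element of $B(\lambda)$ of weight $y\lambda$. We use the following consequence of Kashiwara's theory of extremal weight modules.

**Proposition 2.1** ([Ka, §8.2]). *Fix $y\in W$, $\lambda\in X_+$ and a sign. For $b\in B^\pm$, the vector $b\xi_{y\lambda}$ is zero or belongs to $B(\lambda)$. The nonzero vectors obtained in this way are pairwise distinct.*

The standard embedding $V(\lambda+\mu)\to V(\lambda)\otimes V(\mu)$ sends $\xi_{y(\lambda+\mu)}$ to $\xi_{y\lambda}\otimes\xi_{y\mu}$. Let $B(\lambda)^*$ be the basis dual to $B(\lambda)$, and $S(\lambda)$ its $A$-span. The transposed embeddings make
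$$S=\bigoplus_{\lambda\in X_+}S(\lambda)$$
an $A$-algebra. For $\mathfrak{sl}_N$ it is the algebra of quantum minors on initial columns. An element of $B(\lambda)^*$ is given the weight of the vector to which it is dual. Write $p_{y,\lambda}$ for the element dual to $\xi_{y\lambda}$, so that $p_{y,\lambda}p_{y,\mu}=p_{y,\lambda+\mu}$.

For $u,w\in W$, let $I_w$ and $I^u$ be the ideals of $S$ whose components in degree $\lambda$ are the annihilators of $U^+\xi_{w\lambda}$ and $U^-\xi_{u\lambda}$, respectively. By Proposition 2.1, both are spanned by dual canonical basis elements.

**Lemma 2.2.** *Let $f\in B(\lambda)^*$ have weight $\eta$, and let $\mu\in X_+$.*

1. *If $f\notin I_w$, then $fp_{w,\mu}$ is congruent modulo $I_w$ to an element of $B(\lambda+\mu)^*\setminus I_w$, and this element determines $f$. Moreover, $p_{w,\mu}f\equiv v^{(w\mu,\eta-w\lambda)}fp_{w,\mu}$ modulo $I_w$.*
2. *If $f\notin I^u$, then $p_{u,\mu}f$ is congruent modulo $I^u$ to an element of $B(\lambda+\mu)^*\setminus I^u$. Moreover, $fp_{u,\mu}\equiv v^{(u\mu,\eta-u\lambda)}p_{u,\mu}f$ modulo $I^u$.*

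*Proof.* Let $x\in U^+$ have weight $\gamma$. Then $\Delta(x)$ is $x\otimes1$ plus terms whose second factor has nonzero weight. It is also $K_\gamma\otimes x$ plus terms whose first factor has nonzero weight. Hence
$$(fp_{w,\mu})(x\xi_{w(\lambda+\mu)})=f(x\xi_{w\lambda}),\qquad (p_{w,\mu}f)(x\xi_{w(\lambda+\mu)})=v^{(\gamma,w\mu)}f(x\xi_{w\lambda}).$$
This gives the commutation rule in (1).

Since $f\notin I_w$, it is dual to $b_0\xi_{w\lambda}$ for a unique $b_0\in B^+$, and $f(b\xi_{w\lambda})=\delta_{b,b_0}$ for all $b\in B^+$. Thus $(fp_{w,\mu})(b\xi_{w(\lambda+\mu)})=\delta_{b,b_0}$. It follows that $b_0\xi_{w(\lambda+\mu)}\neq0$, and that $fp_{w,\mu}$ agrees on $U^+\xi_{w(\lambda+\mu)}$ with the basis element dual to this vector. This proves (1).

For $x\in U^-$ of weight $-\gamma$, the corresponding terms of $\Delta(x)$ are $1\otimes x$ and $x\otimes K_{-\gamma}$. The same argument gives (2). ∎

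### 2.3. The algebra $R_q$

Fix $w\in W$. By Lemma 2.2, the elements $p_{w,\lambda}$ are regular and normal in $S/I_w$. Invert them, and let $R$ be the degree zero part of the result. By Lemma 2.2(1), $R$ is a free $A$-module with basis
$$\mathbb B=\{fp_{w,\lambda}^{-1}:\lambda\in X_+,\ f\in B(\lambda)^*\setminus I_w\}.$$
If $f$ has weight $\eta$, we give $fp_{w,\lambda}^{-1}$ the weight $\eta-w\lambda$. This grades $R$ by $Q$, and
$$p_{w,\mu}a=v^{(w\mu,\operatorname{wt}a)}\,a\,p_{w,\mu}\tag{2.1}$$
for homogeneous $a\in R$.

Let $R_q$ be the specialization of $R$ at $v=q$. The commutative algebra $R_1$ has the bracket induced by $(ab-ba)/(v-1)$. The torus $T=\operatorname{Hom}(Q,\mathbb C^\times)$ acts on each $R_q$ through the grading.

For $q\neq1$, the algebra $R_q$ is the quantum Schubert cell algebra of $w$, up to passing to the opposite algebra [DP, Y1, Y2]. The algebra $R_1$ is the coordinate ring of the Schubert cell, with a nonzero multiple of the standard bracket. Neither qualification affects ideals. Two cases are of special interest.

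- Let $\mathfrak g=\mathfrak{sl}_{m+n}$, and let $w$ be the permutation whose inversion roots are $\varepsilon_i-\varepsilon_{m+j}$, $1\le i\le m$, $1\le j\le n$. Then $R_q\cong\mathcal O_q(M_{m,n})$ and $R_1\cong\mathcal O(M_{m,n})$; see [Y1, BGY].
- Let $w=w_0$ be the longest element. For $q\ne1$ we get $U_q^+(\mathfrak g)$, which is generated by the elements whose weights are simple roots.

We also need the usual PBW presentation; see [DP, Y2]. For $q=1$ see [EL].

**Proposition 2.3.** *Let $w=s_{i_1}\cdots s_{i_l}$ be reduced, and put $\beta_j=s_{i_1}\cdots s_{i_{j-1}}\alpha_{i_j}$. There are elements $x_j\in R_q$ of weight $\beta_j$ whose ordered monomials form a basis. Let $R^{(j)}$ be the subalgebra generated by $x_1,\dots,x_j$. For homogeneous $a\in R^{(j-1)}$,*
$$x_ja=q^{c(\beta_j,\operatorname{wt}a)}ax_j+\delta_j(a)\qquad(q\ne1),$$
$$\{x_j,a\}=c(\beta_j,\operatorname{wt}a)\,x_ja+\delta_j(a)\qquad(q=1),$$
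*where $\delta_j(a)\in R^{(j-1)}$. Here $c$ is a nonzero constant, equal to $\pm1$ if $q\neq1$.*

In particular, $R_q$ is noetherian.

## 3. Prime ideals of $R_q$

### 3.1. The strata

For $u\le w$ in the Bruhat order, let $J_u\subseteq R$ be the ideal spanned by the elements $fp_{w,\lambda}^{-1}$ with $f\in I^u\cap S(\lambda)$. It is spanned by a subset of $\mathbb B$. We keep the symbol $J_u$ for its specializations, and put $\mathbb B_u=\mathbb B\setminus J_u$.

**Proposition 3.1.** *The homogeneous prime ideals of $R_q$ are the distinct ideals $J_u$, $u\le w$, and each $R_q/J_u$ is a domain. For $q=1$, the ideal $J_u$ defines the intersection of the Schubert cell of $w$ with the opposite Schubert variety of $u$.*

For $q\neq1$ this is Yakimov's theorem [Y1], extended to all non-roots of unity in [Y2, Y3]. For $q=1$ it follows from the description of the torus orbits of leaves in [GY] and of the ideals of Richardson varieties in [BL].

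Let $D_u$ be the localization of $R_q/J_u$ at all nonzero homogeneous elements, and $Z_u$ its centre. For $\mathfrak p\in\operatorname{Spec}Z_u$, let $P_u(\mathfrak p)$ be the preimage of $\mathfrak pD_u$ in $R_q$. The following is the stratification theorem, together with the Dixmier–Moeglin equivalence. See [GL1] and [BG1, II.2.13, II.8.4], and for $q=1$ see [Go1, §4].

**Proposition 3.2.** *The map $(u,\mathfrak p)\mapsto P_u(\mathfrak p)$ is a bijection onto $\operatorname{Spec}R_q$. The largest homogeneous ideal in $P_u(\mathfrak p)$ is $J_u$, and $\mathfrak pD_u\cap Z_u=\mathfrak p$. The ideal $P_u(\mathfrak p)$ is primitive exactly when $\mathfrak p$ is maximal.*

Let $\Lambda_u\subseteq Q$ be the group of weights of $D_u$. It is generated by the weights of the elements of $\mathbb B_u$, so it does not depend on $q$.

### 3.2. Diagram presentations of the strata

Fix $u\le w$ and a reduced word for $w$. We think of the indices $1,\dots,l$ as boxes; for quantum matrices they form the $m\times n$ grid. Let $D^{(j)}\subseteq D_u$ be generated by the image of $R^{(j)}$ and the inverses of its nonzero homogeneous elements. Thus $D^{(0)}=\mathbb C$ and $D^{(l)}=D_u$. The formulas of Proposition 2.3 extend to $a\in D^{(j-1)}$, with $\delta_j(a)\in D^{(j-1)}$.

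Call the box $j$ *white* if the powers of $x_j$ are left linearly independent over $D^{(j-1)}$, and *shaded* otherwise. The next lemma says that shaded boxes collapse. It is the dichotomy underlying [Ca], and we include a proof that also covers $q=1$.

**Lemma 3.3.** *If the box $j$ is shaded, then $D^{(j)}=D^{(j-1)}$. Consequently, $\Lambda_u$ is generated by the roots $\beta_j$ of the white boxes.*

*Proof.* Write $x=x_j$, $\beta=\beta_j$ and $\delta=\delta_j$. Choose a nontrivial homogeneous relation for $x$ over $D^{(j-1)}$ of least degree $k$. We may take it to be monic:
$$F=x^k+dx^{k-1}+\dots=0.$$

Suppose $q\ne1$. Put $\sigma(a)=q^{c(\beta,\operatorname{wt}a)}a$ and $r=q^{c(\beta,\beta)}$, so that $\sigma\delta=r\delta\sigma$. For homogeneous $a\in D^{(j-1)}$, the relation $Fa-\sigma^k(a)F=0$ has degree less than $k$, so its coefficients vanish. With $a'=\sigma^{k-1}(a)$, the coefficient of $x^{k-1}$ gives
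$$[k]\,\delta(a')+da'-\sigma(a')d=0,\qquad [k]=1+r+\dots+r^{k-1}\ne0.$$
Therefore $y=x+d/[k]$ satisfies $ya=\sigma(a)y$ for all $a\in D^{(j-1)}$.

Rewrite $F=0$ as $y^k+\sum_{i<k}e_iy^i=0$, where $e_i\in D^{(j-1)}$ has weight $(k-i)\beta$. If $y\neq0$, conjugating by $y$ and subtracting gives
$$\sum_{i<k}(r^{k-i}-1)e_iy^i=0.$$
By minimality all $e_i$ vanish, so $y^k=0$, a contradiction. Hence $y=0$ and $x\in D^{(j-1)}$.

Suppose $q=1$. The relation $\{F,a\}-kc(\beta,\operatorname{wt}a)aF=0$ has degree less than $k$. Its coefficient of $x^{k-1}$ gives
$$k\delta(a)+\{d,a\}-c(\beta,\operatorname{wt}a)\,da=0.$$
Therefore $y=x+d/k$ satisfies $\{y,a\}=c(\beta,\operatorname{wt}a)\,ya$. If $y\ne0$, take the bracket of $y$ with the rewritten relation and divide by $c(\beta,\beta)y$. This gives $\sum_{i<k}(k-i)e_iy^i=0$, and the same contradiction follows.

The last assertion holds because a white box adds $\mathbb Z\beta_j$ to the group of weights, while a shaded box adds nothing. ∎

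## 4. Main results

Choose $t\in\mathbb C$ with $t^2=q$, taking $t=1$ when $q=1$. For $b\in\mathbb B$ of weight $\gamma$, put
$$\widehat b=t^{(\gamma,\gamma)/2}\,b\in R_q.$$
The exponent is an integer. Define a linear bijection
$$\Psi:R_1\to R_q,\qquad \Psi(b)=\widehat b\quad(b\in\mathbb B).$$

We consider two cases:

- **A.** $\mathfrak g=\mathfrak{sl}_N$, and $w$ is arbitrary.
- **B.** $\mathfrak g$ is arbitrary, and $w=w_0$.

**Theorem 4.1.** *Suppose that $q$ is not a root of unity. In both cases **A** and **B**, the assignment $P\mapsto\Psi(P)$ is a bijection from the Poisson prime ideals of $R_1$ onto the prime ideals of $R_q$.*

The proof is given in Section 5.

**Corollary 4.2.** *Under the same hypotheses, $\Psi$ induces $T$-equivariant homeomorphisms*
$$\operatorname{Spec}R_1\cong\operatorname{Spec}R_q,\qquad \operatorname{Prim}R_1\cong\operatorname{Prim}R_q,$$
*and $\operatorname{GKdim}R_q/\Psi(P)=\dim R_1/P$. In particular, Goodearl's conjecture holds for $\mathcal O_q(M_{m,n})$ and for $U_q^+(\mathfrak g)$. The space $\operatorname{Prim}\mathcal O_q(M_{m,n})$ is homeomorphic to the space of symplectic leaves of $M_{m,n}$, with the quotient Zariski topology.*

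*Proof.* The bijection and its inverse preserve inclusions. In either prime spectrum, every closed set is a finite union of closures of points. For $R_1$ this uses the fact that the minimal primes over a Poisson ideal are Poisson. Hence the bijection is a homeomorphism.

Since $\Psi$ preserves weights, it commutes with $T$ and preserves the strata. By Proposition 3.2, the primitive ideals are the maximal members of the strata, so they correspond.

The map $\Psi$ also preserves the filtration by height of weights. Thus corresponding quotients have the same Hilbert function for this filtration, and the same Gelfand–Kirillov dimension.

Finally, $\operatorname{Prim}R_1$ is homeomorphic to the space of symplectic cores [Go1, Go2]. The leaves of $M_{m,n}$ are locally closed [BGY], so they coincide with the cores. ∎

## 5. Proof of the Main Result: Independence of $q$

Fix $u\le w$. Until Section 5.3, the pair $(\mathfrak g,w)$ is arbitrary.

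### 5.1. Outline of the proof in an example

For $2\times2$ matrices, the elements of $\mathbb B$ are, up to powers of $q$,
$$x_{11}^ix_{12}^jx_{21}^k{\det}_q^l\qquad\text{and}\qquad x_{22}^ix_{12}^jx_{21}^k{\det}_q^l.$$
The centre belonging to the generic stratum is generated by $\det_q^{\pm1}$ and $(x_{12}/x_{21})^{\pm1}$. Multiplication by these elements shifts the exponents. For instance, the prime ideal generated by $x_{12}-sx_{21}$ is spanned by differences $\widehat{b'}-s\widehat b$, where the pairs $(b',b)$ do not depend on $q$.

In general, we first construct elements $d_\mu$ that shift the basis in this way. We then use the diagram of the stratum to show that the central ones span the whole centre.

### 5.2. Auxiliary lemmas

For $\mu\in X_+$, put $h_\mu=p_{u,\mu}p_{w,\mu}^{-1}$. This is an element of $\mathbb B$ of weight $(u-w)\mu$. It does not belong to $J_u$. Indeed, this can be checked at $q=1$, where $p_{u,\mu}$ is nonzero at the torus fixed point $u$. That point lies in the closure, in the flag variety, of the variety defined by $J_u$.

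Let $d_\mu$ be the image of $\widehat{h_\mu}$ in $R_q/J_u$.

**Lemma 5.1.** *There are injective maps $\theta_\mu:\mathbb B_u\to\mathbb B_u$, $\mu\in X_+$, independent of $q$, with $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$ and the following property. If $b\in\mathbb B_u$ and $k=((u+w)\mu,\operatorname{wt}b)$, then in $R_q/J_u$*
$$d_\mu\widehat b=t^{-k}\,\widehat{\theta_\mu b},\qquad \widehat b\,d_\mu=t^{k}\,\widehat{\theta_\mu b}.$$
*For $q=1$ we also have $\{b,d_\mu\}=k\,b\,d_\mu$.*

*Proof.* We compute over $A$. Write $b=fp_{w,\lambda}^{-1}$ and $\gamma=\operatorname{wt}b$. Then $f\in B(\lambda)^*\setminus I^u$ has weight $w\lambda+\gamma$. By Lemma 2.2(2), $p_{u,\mu}f\equiv f'$ modulo $I^u$ for some $f'\in B(\lambda+\mu)^*$. The element $b'=f'p_{w,\lambda+\mu}^{-1}$ is zero or belongs to $\mathbb B$.

By (2.1) and Lemma 2.2(2), we have modulo $J_u$
$$h_\mu b\equiv v^{-(w\mu,\gamma)}b',$$
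$$bh_\mu\equiv v^{-(w\lambda,u\mu-w\mu)+(u\mu,w\lambda+\gamma-u\lambda)}b'=v^{(u\mu,\gamma)}b'.$$

At $q=1$, the map $b\mapsto b'$ is multiplication by the nonzero element $h_\mu$ of the domain $R_1/J_u$. So $\theta_\mu b:=b'$ lies in $\mathbb B_u$, and $\theta_\mu$ is well defined and injective. The identity $h_\lambda h_\mu=h_{\lambda+\mu}$ in $R_1$ gives $\theta_\lambda\theta_\mu=\theta_{\lambda+\mu}$.

Passing to normalized elements multiplies both right-hand sides by $t^{-((u-w)\mu,\gamma)}$. This gives the two product formulas. The bracket formula follows from $bh_\mu\equiv v^kh_\mu b$. ∎

In particular, the elements $d_\mu$ are normal. Let $\mathcal L_q\subseteq D_u$ be the localization of $R_q/J_u$ at these elements, and put
$$X_u=\{\mu\in X:((u+w)\mu,\Lambda_u)=0\}.$$

**Lemma 5.2.** *There is a linear action $\Theta$ of $X$ on $\mathcal L_q$ with the following properties, where $d_\mu:=\Theta_\mu1$ for all $\mu\in X$.*

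1. *For $\mu\in X_+$ and $b\in\mathbb B_u$, we have $\Theta_\mu\widehat b=\widehat{\theta_\mu b}$. The translates of the elements $\widehat b$, $b\in\mathbb B_u$, form a basis of $\mathcal L_q$.*
2. *Each $d_\mu$ is invertible of weight $(u-w)\mu$. For homogeneous $a\in D_u$ and $k=((u+w)\mu,\operatorname{wt}a)$, we have $ad_\mu=q^kd_\mu a$. If $q=1$, we have $\{a,d_\mu\}=k\,a\,d_\mu$.*
3. *If $\mu\in X_u$, then $d_\mu\in Z_u$, and $\Theta_\mu$ is multiplication by $d_\mu$.*
4. *The map $R_1/J_u\to R_q/J_u$ induced by $\Psi$ extends to a linear bijection $\Psi_u:\mathcal L_1\to\mathcal L_q$ that commutes with $\Theta$.*

*Proof.* For $\mu\in X_+$ and homogeneous $a\in\mathcal L_q$, set
$$\Theta_\mu a=t^{((u+w)\mu,\operatorname{wt}a)}d_\mu a.\tag{5.1}$$
This is a bijection of $\mathcal L_q$, and it sends $\widehat b$ to $\widehat{\theta_\mu b}$ by Lemma 5.1.

Both $\Theta_\lambda\Theta_\mu$ and $\Theta_{\lambda+\mu}$ send $a$ to $t^{((u+w)(\lambda+\mu),\operatorname{wt}a)}d_{\lambda+\mu}a$. So $\Theta$ extends to an action of $X$. The set of $\mu$ for which (5.1) holds is a subgroup, and hence all of $X$.

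Every $d_\mu$ is a scalar multiple of some $d_\lambda d_{\lambda'}^{-1}$ with $\lambda,\lambda'\in X_+$. Thus (2) follows from Lemma 5.1, and (3) follows from (2) and (5.1).

Finally, $\mathcal L_q$ is the directed union of the spaces $\Theta_\mu^{-1}(R_q/J_u)$, $\mu\in X_+$. As a vector space with an action of $X$, it is therefore the span of the direct limit of the set $\mathbb B_u$ under the maps $\theta_\mu$. This limit does not depend on $q$, which gives (1) and (4). ∎

The next lemma extracts a parity condition from each white box. Fix a reduced word for $w$.

**Lemma 5.3.** *Let $z\in D^{(j)}$ be nonzero and homogeneous of weight $\nu$, and let $\vartheta\in Q$. Suppose that for all homogeneous $a\in D^{(j)}$*
$$za=q^{c(\vartheta,\operatorname{wt}a)}az\quad(q\ne1),\qquad \{z,a\}=c(\vartheta,\operatorname{wt}a)\,za\quad(q=1).$$
*Then $\langle\vartheta-\nu,\beta_i^\vee\rangle$ is even for every white box $i\le j$. If $\vartheta=\nu=0$, then $z\in\mathbb C$.*

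*Proof.* We use induction on $j$, the case $j=0$ being trivial. By Lemma 3.3 we may assume that the box $j$ is white. Write $x=x_j$ and $\beta=\beta_j$.

The ring $D^{(j)}$ is obtained from the skew or Poisson polynomial ring $D^{(j-1)}[x]$ by inverting the nonzero homogeneous polynomials. These have invertible leading coefficients. So we can expand $z$ as a Laurent series in $x^{-1}$:
$$z=z'x^k+\text{lower powers of }x.$$
Here $z'\in D^{(j-1)}$ is nonzero of weight $\nu'=\nu-k\beta$.

First take $a\in D^{(j-1)}$ in the hypothesis, and compare coefficients of $x^k$. This shows that $z'$ satisfies the hypothesis in $D^{(j-1)}$, with $\vartheta'=\vartheta-k\beta$. Since $\vartheta'-\nu'=\vartheta-\nu$, the parity statement for $i<j$ follows by induction.

Next take $a=x$. If $q\ne1$, the coefficients of $x^{k+1}$ in $zx$ and $xz$ are $z'$ and $q^{c(\beta,\nu')}z'$. If $q=1$, the coefficient of $x^{k+1}$ in $\{z,x\}$ is $-c(\beta,\nu')z'$. In both cases we get $(\vartheta+\nu',\beta)=0$, that is,
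$$\langle\vartheta+\nu,\beta^\vee\rangle=2k.\tag{5.2}$$
Since $\langle\nu,\beta^\vee\rangle$ is an integer, this proves the parity statement for $i=j$.

If $\vartheta=\nu=0$, then $k=0$ by (5.2), and $z'\in\mathbb C$ by induction. If $z-z'$ were nonzero, it would satisfy the same hypothesis with a negative leading exponent, contradicting (5.2). ∎

### 5.3. The cases A and B

**Proposition 5.4.** *In both cases **A** and **B**, the centre $Z_u$ is spanned by the elements $d_\mu$, $\mu\in X_u$.*

*Proof.* The centre is graded. Let $z\in Z_u$ be nonzero and homogeneous of weight $\nu$. We first find $\mu'\in X$ such that
$$\kappa:=\mu'-\tfrac12\nu\quad\text{is orthogonal to }\Lambda_u.\tag{5.3}$$

*The case **A**.* Write $\nu=(\nu_1,\dots,\nu_N)\in\mathbb Z^N$. Form a graph on $\{1,\dots,N\}$ with an edge $\{a,b\}$ for each white root $\varepsilon_a-\varepsilon_b$. For quantum matrices, this graph joins a row to a column when their common box is white.

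By Lemma 5.3 with $\vartheta=0$, the parity of $\nu_a$ is constant on each connected component. Add $\frac12$ to the coordinates of $\frac12\nu$ on every component where this parity is odd. The result lies in $\mathbb Z^N$; let $\mu'$ be its image in $X$. Then $\mu'-\frac12\nu$ is orthogonal to all white roots, and these generate $\Lambda_u$ by Lemma 3.3.

*The case **B**.* The weight space of $R$ belonging to a simple root $\alpha_i$ is spanned by a single element of $\mathbb B$. Let $I$ be the set of those $i$ for which this element lies outside $J_u$. For $q\neq1$ these weight spaces generate $R_q$, so
$$\Lambda_u=\sum_{i\in I}\mathbb Z\alpha_i.$$
Neither side depends on $q$, so this holds for $q=1$ as well.

For $i\in I$, choose a reduced word for $w_0$ that starts with $i$. Then $x_1$ is nonzero in $D_u$ and has nonzero weight, so the first box is white by Lemma 3.3. By Lemma 5.3, $\langle\nu,\alpha_i^\vee\rangle$ is even. With $\omega_i$ the fundamental weights, we can therefore take
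$$\mu'=\sum_{i\in I}\tfrac12\langle\nu,\alpha_i^\vee\rangle\,\omega_i.$$

*Conclusion in both cases.* Put $\pi=wu^{-1}$. Since $z$ is central, Lemma 5.2(2) gives $((u+w)\lambda,\nu)=0$ for all $\lambda\in X$. Hence $u^{-1}\nu+w^{-1}\nu=0$, that is, $\pi\nu=-\nu$.

The weights of the elements $d_\lambda$ show that $(1-\pi)X=(u-w)X\subseteq\Lambda_u$. So (5.3) implies $\pi\kappa=\kappa$. For $\mu=u^{-1}\mu'$ we obtain
$$(u-w)\mu=(1-\pi)(\tfrac12\nu+\kappa)=\nu,\qquad (u+w)\mu=(1+\pi)(\tfrac12\nu+\kappa)=2\kappa.$$
Thus $\mu\in X_u$, and $zd_\mu^{-1}$ is central of weight zero. By Lemma 5.3, it is a scalar. ∎

*Proof of Theorem 4.1.* Write $Z_u(1)$ and $Z_u(q)$ for the two centres. By Proposition 5.4 they lie in $\mathcal L_1$ and $\mathcal L_q$. By Lemma 5.2(3) and (4), $\Psi_u$ restricts to an algebra isomorphism $Z_u(1)\to Z_u(q)$, and
$$\Psi_u(za)=\Psi_u(z)\Psi_u(a),\qquad z\in Z_u(1),\ a\in\mathcal L_1.\tag{5.4}$$

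Nonzero homogeneous elements of $Z_u$ are invertible in $Z_u$, so every graded $Z_u$-module is free. Hence $\mathcal L_q$ is a direct summand of the $Z_u$-module $D_u$. For $\mathfrak p\in\operatorname{Spec}Z_u$ this gives
$$P_u(\mathfrak p)/J_u=\mathfrak p\mathcal L_q\cap(R_q/J_u),\tag{5.5}$$
for $q=1$ as well as for $q\ne1$.

By (5.4) and (5.5),
$$\Psi\big(P_u(\mathfrak p)\big)=P_u\big(\Psi_u(\mathfrak p)\big),\qquad \mathfrak p\in\operatorname{Spec}Z_u(1).$$
The map $\Psi$ on the left is the same for every $u$. Proposition 3.2 now gives the theorem. ∎

## 6. Inclusions between prime ideals of $R_q$

### 6.1. The gluing of the strata

Let $q\ne1$, and suppose that $J_u\subseteq J_{u'}$. Write $a\mapsto\bar a$ for the quotient map $R_q/J_u\to R_q/J_{u'}$. Following [BG2], let $Z_{uu'}$ consist of those $z\in Z_u$ for which $ze\in R_q/J_u$ for some homogeneous $e\in R_q/J_u$ with $\bar e\neq0$. For such $z$, put
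$$\varphi_{uu'}(z)=\overline{ze}\;\bar e^{-1}\in D_{u'}.$$

If $e'$ is another choice, then $(ze)ae'=ea(ze')$ for all $a\in R_q/J_u$. This shows that $\varphi_{uu'}(z)$ is central and independent of $e$. Taking products of denominators shows that $Z_{uu'}$ is an algebra and that $\varphi_{uu'}:Z_{uu'}\to Z_{u'}$ is a homomorphism.

Brown and Goodearl conjectured that the maps $Z_u\supseteq Z_{uu'}\to Z_{u'}$ determine the gluing of the strata, in the following way.

**Theorem 6.1.** *In both cases **A** and **B**, we have $P_u(\mathfrak p)\subseteq P_{u'}(\mathfrak p')$ if and only if*
$$J_u\subseteq J_{u'}\qquad\text{and}\qquad\varphi_{uu'}(\mathfrak p\cap Z_{uu'})\subseteq\mathfrak p'.$$

*Proof.* Suppose that the inclusion holds. Taking largest homogeneous subideals gives $J_u\subseteq J_{u'}$. If $z\in\mathfrak p\cap Z_{uu'}$ and $e$ is as above, then $ze\in P_u(\mathfrak p)/J_u$. Hence
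$$\varphi_{uu'}(z)\in\mathfrak p'D_{u'}\cap Z_{u'}=\mathfrak p'.$$

For the converse, split the basis of $\mathcal L_q$ from Lemma 5.2(1) into $X_u$-orbits. By Proposition 5.4, the span of an orbit is $Z_ue$, for any element $e$ of that orbit. Both $\mathfrak p\mathcal L_q$ and $R_q/J_u$ are direct sums of their intersections with these spans. By (5.5), it therefore suffices to consider an element $a\in P_u(\mathfrak p)/J_u$ supported on one orbit, and to show that $\bar a\in\mathfrak p'D_{u'}$.

If $\bar a=0$, there is nothing to prove. Otherwise, some basis element $e\in R_q/J_u$ occurring in $a$ has $\bar e\ne0$. We have $a=ze$ with $z\in\mathfrak p$. Thus $z\in\mathfrak p\cap Z_{uu'}$, and $\bar a=\varphi_{uu'}(z)\bar e\in\mathfrak p'D_{u'}$. ∎

### 6.2. The remaining Schubert cells

The hypotheses **A** and **B** were used only to obtain (5.3). We do not know whether Theorem 4.1 holds for every pair $(\mathfrak g,w)$. It does hold modulo the finite group $T_2=\operatorname{Hom}(Q,\{\pm1\})\subseteq T$.

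**Proposition 6.2.** *For every simple $\mathfrak g$, every $w\in W$ and every $q$ that is not a root of unity, $\Psi$ induces a homeomorphism*
$$(\operatorname{Spec}R_1)/T_2\cong(\operatorname{Spec}R_q)/T_2.$$

*Proof.* The fixed ring $Z_u^{T_2}$ is spanned by the central elements of weight $\nu\in2Q$. For these, (5.3) holds with $\mu'=\frac12\nu$. So the last part of the proof of Proposition 5.4 shows that $Z_u^{T_2}$ is spanned by the $d_\mu$ with $\mu\in X_u$ and $(u-w)\mu\in2Q$. As in the proof of Theorem 4.1, $\Psi_u$ identifies the fixed rings for $1$ and $q$. Moreover, $\Psi$ matches the preimages of the ideals $\mathfrak p_0D_u$, for $\mathfrak p_0\in\operatorname{Spec}Z_u^{T_2}$.

The primes $\mathfrak p_0$ correspond to the $T_2$-orbits of primes $\mathfrak p$ of $Z_u$. Each nonzero $T_2$-eigenspace of $Z_u$ contains a unit, so every $T_2$-stable ideal is generated by its fixed elements. In particular,
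$$\bigcap_{s\in T_2}s\mathfrak p=\mathfrak p_0Z_u.$$
As $D_u$ is free over $Z_u$, the preimage of $\mathfrak p_0D_u$ is $\bigcap_{s\in T_2}sP_u(\mathfrak p)$.

Thus $\Psi$ matches the intersections of the $T_2$-orbits of prime ideals, and therefore all finite intersections of these. Such intersections are exactly the ideals of the $T_2$-stable closed subsets, and the proposition follows. ∎
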